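\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Csst}{\mathbb{C}_{\mathrm{SST}}}
\newcommand{\Cbiso}{\mathbb{C}_{\mathrm{biso}}}
\newcommand{\Ciso}{\mathbb{C}_{\mathrm{iso}}}
\newcommand{\cn}[1]{\|#1\|_{\mathrm{coef}}}

\title{Sharp computational rates for estimating\\ a stochastically transitive matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of an $n\times n$ strongly stochastically transitive (SST) matrix from about $n^2$ random comparisons. The minimax squared error is of order $n$, and it has long been conjectured that efficient estimators cannot reach it. We determine the exponent of this gap at coarse resolutions. For one polynomial-time estimator and all $h$, the errors larger than $h$ contribute at most $n/\sqrt h$ to the squared error, up to logarithms. For every low-degree polynomial estimator they contribute at least a constant times $nh^{-1/2+\eta}$, for any $\eta>0$ and any small $h\geq n^{-c(\eta)}$. It follows that, among the entrywise $\ell_q$ losses with $q\geq 2$, the minimax rate is attained in polynomial time when $q\geq 5/2$, and is missed by a power of $n$ by low-degree estimators when $q<5/2$. The lower bound rests on a very small monotone perturbation which cancels the effect of a planted structure on all tree counts up to any fixed order.
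\end{abstract}

\section{Introduction}

In a tournament between $n$ players, let $M_{ij}$ be the probability that $i$ beats $j$. The strong stochastic transitivity (SST) model only asks for a ranking in which a better player does at least as well as a weaker one against every opponent. Its analogue in crowdsourcing is the bi-isotonic model, where experts and questions carry two separate unknown orders.

The statistical cost of this flexibility is small. Least squares estimates $M$ with a squared Frobenius error of order $n$ up to logarithms, as in parametric models \cite{SBGW,MPW}. No polynomial-time method is known to do so, and the existence of a statistical-computational gap has been a central question on these models for a decade \cite{Bern,FMR,MPW,LM,PCV,CV}. The answer is not obvious. Gaps were also suspected in the isotonic model and in the bi-isotonic model with one permutation, and efficient optimal procedures were later found in both \cite{PCV22,PCV}.

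We split the error according to its resolution, and ask how much of the squared loss must come from entries that are wrong by more than $h$. Without computational constraints the answer is $n$. We show that it becomes $n/\sqrt h$ for efficient estimators, by giving an algorithm and a matching lower bound for low-degree polynomials. The lower bound holds in the exact SST model, with Bernoulli outcomes and uniform sampling.

\subsection{Problem formulation}

Let $\Ciso$ be the set of $M\in[0,1]^{n\times d}$ for which there is a permutation $\pi^*$ such that $M_{\pi^{*-1}}=(M_{\pi^{*-1}(i),j})$ has nondecreasing columns. When $n=d$, we set
\[
\Cbiso=\{M: M\in\Ciso,\ M^T\in\Ciso\},\qquad \Csst=\{M\in\Ciso: M_{ij}+M_{ji}=1\text{ for all }i,j\}.
\]
Note that $\Csst\subset\Cbiso$. We use the observation model of \cite{MPW,PCV}, with one observation per entry on average. We draw $N\sim\mathrm{Poi}(nd)$ and independent uniform positions $x_t\in[n]\times[d]$, and observe
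\begin{equation}\label{eq:model}
y_t=M_{x_t}+\varepsilon_t,\qquad t=1,\dots,N .
\end{equation}
Given the positions, the $\varepsilon_t$ are independent, centered and $1$-subGaussian, and the law of $\varepsilon_t$ depends only on $x_t$. In a \emph{tournament}, $y_t$ is Bernoulli with mean $M_{x_t}$.

For an error matrix $\Delta$ and a resolution $h\in(0,1]$, define
\[
\cN_h(\Delta)=\sum_{i,j}\1\{|\Delta_{ij}|>h\},\qquad \cL_h(\Delta)=\sum_{i,j}\Delta_{ij}^2\,\1\{|\Delta_{ij}|>h\},\qquad \|\Delta\|_q^q=\sum_{i,j}|\Delta_{ij}|^q .
\]
An estimator $\hat M$ has \emph{degree $D$} if each $\hat M_{ij}$ is a polynomial of degree at most $D$ in $(y_t)$. Its coefficients may be arbitrary functions of the design $(N,x_1,\dots,x_N)$. Failure of such estimators for $D\gg\log n$ is a standard form of evidence for computational hardness \cite{SW,CV}.

\subsection{Past results on the SST model and our contributions}

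The best polynomial-time Frobenius risk went from $n^{3/2}$ \cite{SBGW} to $n^{5/4}$ \cite{MPW}, then to $n^{7/6+o(1)}$ \cite{LM} and to $n^{7/6}$ up to logarithms \cite{PCV}. Graf, Carpentier and Verzelen \cite{GCV} showed that any given level set of $M$ can be recovered at tolerance $h$ with about $n/h^2$ mistakes in polynomial time, which is minimax optimal. They deduced that a gap can only come from matrices taking many values. Adding up their bound over $1/h$ levels gives $\cL_h$ of order $n/h$. On the negative side, planted clique limits adaptation to simple SST matrices \cite{Bern}, and there are low-degree lower bounds for a single planted submatrix \cite{SW,CV}. None of these lower bounds exceeds the minimax rate $n$.

Table~\ref{tab} summarizes our results. In each line, the algorithm and the lower bound meet.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|c|c|}
\hline
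Loss & Minimax & From \cite{GCV,PCV} & Polynomial time & Low-degree bound\\ \hline
$\cL_h$ & $n$ & $nh^{-1}\wedge n^{7/6}$ & $nh^{-1/2}$ & $nh^{-1/2+\eta}$\\ \hline
Frobenius, about $K$ levels & $n$ & $nK\wedge n^{7/6}$ & $nK^{1/2}$ & $nK^{1/2-\eta}$\\ \hline
$\|\cdot\|_q^q$, $q\geq2$ & $n$ & $n$ for $q\geq3$ & $n$ for $q\geq5/2$ & $n^{1+c(q)}$ for $q<5/2$\\ \hline
\end{tabular}
\caption{Rates in the SST model, up to logarithms. The last two columns are proved here. The first two lower bounds hold for any $\eta>0$, when $1/h$ and $K$ are large and at most $n^{c(\eta)}$.}
\label{tab}
\end{table}

These results have two limitations. First, the lower bound concerns low-degree estimators. It is not a reduction from planted clique, and low-degree predictions are known to fail for some problems \cite{JV,Mao26}. Second, the case $q=2$ gives a polynomial gap for the Frobenius risk over the whole SST class, but we do not determine its exponent. That would require matching bounds at resolutions finer than $n^{-c(\eta)}$.

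\subsection{Implications for other models and connection to the literature}

Our lower bounds are proved on $\Csst$ and our upper bounds on $\Cbiso$, so the first and last lines of Table~\ref{tab} also hold for square crowdsourcing matrices.

Pilliat, Carpentier and Verzelen \cite{PCV} obtain the rate $n^{7/6}$ by ranking rows and columns separately, each time using monotonicity in one direction only. Our estimator does the same. This seems wasteful, because the minimax rate $n$ relies on the two constraints jointly. The lower bound shows that, at coarse resolutions, no low-degree estimator gains a power of $h$ by combining them.

\subsection{Overview of our techniques}

\emph{The planted structure.} Cut the rows and the columns into $m\asymp1/h$ known groups of size about $p=n/m$. Let the matrix increase by $10h$ from one group to the next. A hidden fraction $m^{-1/2}$ of the $m^2$ blocks is \emph{active}, and a hidden fraction $\epsilon$ of the players are \emph{stars}. In an active block, the entries between two stars are raised by $5h$. Row sums do not reveal the stars as long as $\epsilon^2ph^2\ll1$. At this limit, missing the raised entries costs $n^2m^{-1/2}\epsilon^2h^2\asymp n/\sqrt h$.

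This instance is easy, however. Each group contains far more than $\sqrt p$ stars, so block sums reveal the active blocks. If the block sums are corrected, one can use the covariance of the row sums within blocks, then paths of length three, and so on. The squared signal-to-noise ratio of a tree count with $e$ edges is at most about $m^{O(1)}(\epsilon^2ph^2)^e$. To approach the exponent $1/2$, we must therefore neutralize trees of arbitrarily large size, while keeping the matrix exactly monotone.

\emph{The monotone background.} We give the other players hidden types, which act through a fixed nondecreasing kernel of size less than $n^{-1/2}$. The kernel is built so that small changes in the proportions of the types can move all the tree densities independently. We then tune these proportions, as a function of the active blocks, to cancel the contribution of the stars. Changing proportions never breaks monotonicity. A cumulant expansion shows that nothing else is visible at low degree.

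Hiding a signal by matching moments is a classical idea \cite{DKS}, and it is done with small perturbations for sparse PCA in \cite{DKNS}. Here the perturbation has to be monotone and to act on rows and columns together. We use the cumulant bound of Schramm and Wein \cite{SW}, and condition on latent variables as in \cite{EGV}.

\emph{The algorithm.} Its two ingredients come from \cite{LM,PCV22,PCV}: selecting columns by looking at neighboring rows, and comparing rows along spectral directions. We organize them so that each resolution is controlled separately.

\subsection{Notation}

We write $a\lesssim b$ if $a\leq C\log^C(nd)\,b$ for a numerical constant $C$. The constants $C$ are numerical and the constants $C_J$ depend only on $J$. Both may change from line to line. We write $M_i$ for row $i$ of $M$, $M(P,Q)$ for a submatrix, and $\overline M_{U,j}$ for the mean of $M_{ij}$ over $i\in U$. The joint cumulant of random variables is denoted by $\kappa(\cdot,\dots,\cdot)$. We always assume $n\geq2$.

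\section{Results}

\subsection{Lower bounds}

We first record the statistical benchmark.

\begin{proposition}\label{prop:minimax}
Let $h<1/4$ and $q\geq2$. In a tournament, the minimax risks over $\Csst$ for the losses $\cL_h(\hat M-M)$ and $\|\hat M-M\|_q^q$ are $\lesssim n$. They are at least $cn$, where $c>0$ depends only on $q$.
\end{proposition}

Our main result is that low-degree estimators lose a factor $h^{-1/2}$.

\begin{theorem}\label{th:LB}
For every $\eta\in(0,1/2)$ there is $c>0$ with the following property. If $n^{-c}\leq h\leq c$, there is a prior on $\Csst$ under which, in a tournament, every estimator $\hat M$ of degree $D\leq h^{-c}$ satisfies
\[
\E\,\cL_h(\hat M-M)\ \geq\ c\,n\,h^{-1/2+\eta}.
\]
\end{theorem}

The degree can exceed any given power of $\log n$ once $1/h$ is a large enough power of $\log n$. It can be a power of $n$ when $1/h$ is. The estimator may depend on the prior, so it knows the group of every player and is not charged for a preliminary sorting. The proof applies without change when each pair is compared exactly once.

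\subsection{Permutation estimation at every resolution}

The next theorem holds in the isotonic model. The estimator $\hat\pi$ is defined in Section~\ref{sec:algo} and runs in polynomial time.

\begin{theorem}\label{th:perm}
Let $M\in\Ciso$ and $\Delta=M_{\hat\pi^{-1}}-M_{\pi^{*-1}}$. With probability at least $1-(nd)^{-2}$, we have $\|\Delta\|_1\lesssim n\sqrt d$ and, for all $h\in(0,1]$,
\[
\cN_h(\Delta)\lesssim \frac{n+\sqrt{nd/h}}{h^2}.
\]
\end{theorem}

Summing over dyadic resolutions gives $\cL_h(\Delta)\lesssim n+\sqrt{nd/h}$. Since $\|\Delta\|_F^2\leq h\|\Delta\|_1+\cL_h(\Delta)$, the choice $h=n^{-1/3}$ recovers the optimal rate $n+n^{2/3}\sqrt d$ of \cite{PCV} in model \eqref{eq:model}.

\subsection{Reconstruction of the matrix $M$}

\begin{theorem}\label{th:UB}
There is a polynomial-time estimator $\hat M$ such that, for all $M\in\Cbiso$ and all $h\in(0,1]$,
\[
\E\,\cN_h(\hat M-M)\lesssim \frac{n}{h^{5/2}}\wedge\frac{n^{3/2}}{h}\qquad\text{and}\qquad \E\,\cL_h(\hat M-M)\lesssim \frac{n}{\sqrt h}\wedge n^{7/6}.
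\]
\end{theorem}

The estimator does not depend on $h$. Its bound matches Theorem~\ref{th:LB} up to the factor $h^{\eta}$ and logarithms. The term $n^{7/6}$ shows that $n/\sqrt h$ cannot be the polynomial-time rate for all $h$, so some restriction on $h$ is needed for such a match.

\subsection{The size of the gap and the threshold $q=5/2$}

For an even integer $K$, let $\mathbb C_K$ be the set of $M\in\Csst$ whose entries are all within $n^{-1/2}$ of the grid $\{0,1/K,\dots,1\}$. These matrices take at most $K+1$ values, up to a perturbation whose squared Frobenius norm is at most the minimax rate $n$.

\begin{corollary}\label{cor:K}
Let $K\leq\sqrt n/8$ be even. In a tournament, the minimax squared Frobenius risk over $\mathbb C_K$ is $n$ up to logarithms, and a polynomial-time estimator has risk $\lesssim n\sqrt K$. For every $\eta\in(0,1/2)$ there is $c>0$ such that, if $1/c\leq K\leq n^c$, every estimator of degree at most $K^c$ has maximum risk at least $c\,nK^{1/2-\eta}$.
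\end{corollary}

This quantifies the observation of \cite{GCV} that a gap needs many levels: $K$ levels cost a factor $\sqrt K$. The last corollary identifies the losses for which there is a gap on the whole class.

\begin{corollary}\label{cor:q}
Fix $q\geq2$ and consider a tournament.
\begin{enumerate}
\item If $q\geq5/2$, the estimator of Theorem~\ref{th:UB} satisfies $\sup_{M\in\Csst}\E\|\hat M-M\|_q^q\lesssim n$. It is therefore minimax optimal up to logarithms.
\item If $q<5/2$, there is $c=c(q)>0$ such that, for large $n$, every estimator of degree at most $n^c$ satisfies $\sup_{M\in\Csst}\E\|\hat M-M\|_q^q\geq n^{1+c}$.
\end{enumerate}
\end{corollary}

\section{Description of the procedure}\label{sec:algo}

\subsection{Subsampling}

Set
\[
s_{\max}=\lceil\log_2n\rceil,\quad \chi=2(1+\log_2n),\quad t_{\max}=\lceil3\chi\log(nd)\rceil,\quad L=2+s_{\max}(2+4t_{\max}).
\]
Assign each observation to one of $L$ batches uniformly at random. For each batch, let $Y_{ij}$ be its first response at position $(i,j)$ divided by $1-e^{-1/L}$, and let $Y_{ij}=0$ if there is none. This gives $L$ independent \emph{copies} $Y=M+E$, where $E$ has independent centered entries that are subGaussian with parameter $CL$. Each step below uses fresh copies. We put $\tau=C'L\sqrt{\log(nd)}$, where $C'$ is a large numerical constant.

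\subsection{Tests and compatible rankings}

To \emph{test} a unit vector $w\in\mathbb R_+^d$, compute the scores $S_i(w)=\langle Y_i,w\rangle$ on a fresh copy and sort them as $S_{(1)}(w)\leq\dots\leq S_{(n)}(w)$. For a row $i$ and a rank $c\in[n]$, let
\[
\hat\delta(i,c)=\max_w|S_i(w)-S_{(c)}(w)|,
\]
where $w$ ranges over all vectors tested so far. A permutation $\pi$ is \emph{compatible} if $\hat\delta(i,\pi(i))\leq2\tau$ for all $i$. One can be found by bipartite matching. If there is none, we use the identity.

\subsection{The estimator $\hat\pi$}

First test $\1/\sqrt d$. Then run the epochs $s=0,\dots,s_{\max}-1$. Let $u_s=20\tau(s_{\max}-s)$. During epoch $s$, the \emph{group} of the rank $c$ is
\[
P(c)=\{i:\hat\delta(i,c)\leq u_s-10\tau\}.
\]
It shrinks as more vectors are tested. An epoch treats in parallel, on the same copies, all triples $(c,p,h)$ where $c\in[n]$, and $p\in[1,n]$ and $h\in[1/(2nd),1]$ are powers of two.

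\begin{enumerate}
\item \textbf{Selection of columns.} Let $\hat\pi_s$ be compatible at the start of the epoch, and let $k_h=\lceil(8\tau/h)^2\rceil$. Let $U$ be the set of rows that $\hat\pi_s$ ranks in $[c+4p,c+4p+k_h)$, and $V$ the set of rows that it ranks in $(c-4p-k_h,c-4p]$. Ranks above $n$ are filled with virtual noiseless rows of ones, and ranks below $1$ with rows of zeros. On a fresh copy, select
\[
Q=\{j\in[d]:\overline Y_{U,j}-\overline Y_{V,j}\geq h/2\}.
\]
If $Q$ is empty, skip the next two steps.
\item \textbf{Averages.} Test $\1_Q/\sqrt{|Q|}$.
\item \textbf{Spectral directions.} Repeat the following $t_{\max}$ times, with $Q$ fixed. Restrict three fresh copies to $P(c)\times Q$ and center their columns, which gives $Z^1,Z^2,Z^3$. Let $\hat v$ be a leading left singular vector of $Z^1(Z^2)^T$, and let $\hat z=(Z^3)^T\hat v$. If $\hat z\neq0$, test $|\hat z|/\|\hat z\|_2$, extended by zero outside $Q$.
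\end{enumerate}

The output $\hat\pi$ is a permutation that is compatible after the last epoch.

\subsection{The estimator $\hat M$}

Let $n=d$. Rank the rows by $\hat\pi$, and rank the columns by the same procedure applied to the transposed copies. For $l\geq1$ with $h_l=2^{-l}\geq n^{-1/2}$, cut both rankings into intervals with lengths in $[b_l,2b_l)$, where $b_l=\lceil\tau/h_l\rceil$. This is possible unless $n$ is bounded by a constant, in which case there is nothing to prove. Let $\hat M^l$ be the matrix of block averages of the last copy.

We combine these estimators in the manner of Lepski's method. Start from $\tilde M^0=1/2$. Let $\tilde M^l_{ij}$ be the point of $[\tilde M^{l-1}_{ij}-15h_l,\ \tilde M^{l-1}_{ij}+15h_l]$ closest to $\hat M^l_{ij}$. Then $\hat M$ is the last $\tilde M^l$, clipped to $[0,1]$.

\subsection{Comments on the procedure}

Steps 1 to 3 are simplified forms of the three steps of the local ranking procedure in \cite{PCV}. The quantity $\sqrt{nd/h}$ also appears inside their proof. Their argument contracts the total variance of the groups. It thus gives no information on coarse errors once that variance is dominated by fine ones. We instead freeze $Q$ during an epoch and contract the variance on $Q$ alone. Attaching groups to ranks through order statistics also removes the need for a comparison graph.

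\section{Moving tree densities with a monotone kernel}\label{sec:trees}

This section states the main tool for Theorem~\ref{th:LB}. It does not use the rest of the paper.

Fix $J\geq1$ and $m\geq2$. There are $m$ \emph{row colors} and $m$ \emph{column colors}. A \emph{colored tree} $H$ is a tree whose vertices $v$ have colors $c(v)$, with each edge joining a row color to a column color. We write $|H|$ for its number of edges. Let $\cT_J$ be the set of colored trees with $0\leq|H|\leq J$, up to color-preserving isomorphism.

A \emph{kernel} on a finite set $\Omega$ of types is a family $G=(G_{ab})$ of functions on $\Omega^2$, indexed by a row color $a$ and a column color $b$. Given one signed measure $\mu_c$ on $\Omega$ per color, the density of $H$ is
\[
t_H(G,\mu)=\int\prod_{uv\in H}G_{c(u)c(v)}(\omega_u,\omega_v)\prod_{v}d\mu_{c(v)}(\omega_v),
\]
where each edge is written with its row end first. Given a probability measure $\mu^0$, used for all colors, and a family $\nu=(\nu_c)$ of signed measures, let
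\[
\Lambda_H(\nu)=\frac{d}{ds}\,t_H(G,\mu^0+s\nu)\Big|_{s=0}.
\]

\begin{proposition}\label{prop:trees}
There are an integer $\omega_\star\leq m^{C_J}$, a probability measure $\mu^0$ on $\Omega=\{0,\dots,\omega_\star-1\}$ giving mass at least $m^{-C_J}$ to each point, and a kernel
\[
G_{ab}(\omega,\omega')=\omega+\omega'+g_{ab}(\omega,\omega'),\qquad g_{ab}(\omega,\omega')\in\{0,1\},
\]
such that the map $\nu\mapsto(\Lambda_H(\nu))_{H\in\cT_J}$ has a linear right inverse whose $\ell_1\to\ell_1$ norm is at most $m^{C_J}$.
\end{proposition}

Any kernel of this form is nondecreasing in both arguments. Independence of subgraph counts is classical, see Graham and Szemer\'edi \cite{GS} for trees and Erd\H{o}s, Lov\'asz and Spencer \cite{ELS} for connected graphs. What we need in addition is monotonicity, and a bound on the inverse that is polynomial in the number of colors.

\appendix

\section{Proof of Theorem~\ref{th:perm}}

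\subsection{Notation and concentration}

Relabel the rows so that $\pi^*=\mathrm{id}$. Let $E$ be a fixed $p\times q$ submatrix of the noise of one copy, and let $A$ be a fixed $p\times q$ matrix. Each of the bounds
\begin{equation}\label{eq:conc}
|\langle E,A\rangle|\leq\tau\|A\|_F,\qquad\|E\|_{\op}\leq\tau(\sqrt p+\sqrt q),\qquad\|AE^T\|_{\op}\leq\tau\sqrt p\,\|A\|_{\op}
\end{equation}
fails with probability at most $(nd)^{-C}$, where $C$ is as large as we wish if $C'$ is large. The first is the subGaussian tail bound. The other two follow from it by the usual net argument. For the third, note that $x^TAE^Ty$ is subGaussian with parameter $CL\|A\|_{\op}$ for unit vectors $x,y\in\mathbb R^p$. We use \eqref{eq:conc} polynomially many times, always with $A$ and the position of the submatrix independent of the copy in question. We work on the event, of probability at least $1-(nd)^{-2}$, where all these uses are valid.

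Let $\delta(i,i')=\max_w|\langle M_i-M_{i'},w\rangle|$, over the vectors tested so far. This is a pseudometric. Since $w\geq0$, the sequence $\langle M_i,w\rangle$ is nondecreasing in $i$. Hence $\delta(i,i')$ can only increase when the interval between $i$ and $i'$ is enlarged, and the balls of $\delta$ are intervals. Moreover $|S_{(c)}(w)-\langle M_c,w\rangle|\leq\tau$, so that
\begin{equation}\label{eq:delta}
|\hat\delta(i,c)-\delta(i,c)|\leq2\tau .
\end{equation}
Thus the identity is compatible, and every compatible $\pi$ satisfies $\delta(i,\pi(i))\leq4\tau$. The entries of $M_i-M_{i'}$ all have the same sign. Therefore, whenever $\1_Q/\sqrt{|Q|}$ has been tested,
\begin{equation}\label{eq:l1}
\sum_{j\in Q}|M_{ij}-M_{\hat\pi(i),j}|\leq4\tau\sqrt{|Q|}\qquad\text{for all }i.
\end{equation}
The rows of $\Delta$ are the vectors $M_i-M_{\hat\pi(i)}$. Taking $Q=[d]$ proves $\|\Delta\|_1\lesssim n\sqrt d$.

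\subsection{The spectral step}

Let $\Theta(P,Q)$ be the matrix $M(P,Q)$ with centered columns.

\begin{lemma}\label{lem:spectral}
Fix an epoch and a triple $(c,p,h)$. If $|P(c)|\leq4p$ at the start of the epoch, then $\|\Theta(P(c),Q)\|_F^2\lesssim p+\sqrt{p|Q|}$ at its end.
\end{lemma}

\begin{proof}
Consider one repetition of Step 3. Let $P$ and $P'\subset P$ be the group before and after it, with centered matrices $\Theta$ and $\Theta'$. Put $r=|P|$, $q=|Q|$ and $\lambda=\|\Theta\|_{\op}$.

We first show that $\|\Theta\|_F^2\leq\chi\lambda^2$, a variant of a lemma of \cite{PCV22}. Let $e_l$ be the normalized indicator of the top $2^l$ rows of $P$, and let $\vartheta$ be a column of $\Theta$. The entries of $\vartheta$ whose position from the top lies in $[2^l,2^{l+1})$ are at most $2^{-l/2}\langle\vartheta,e_l\rangle$. Hence $\|\vartheta_+\|_2^2\leq\sum_l\langle\vartheta,e_l\rangle^2$. The negative part is handled with the bottom rows. Summing over the columns and using $\|\Theta^Te_l\|_2\leq\lambda$ proves the claim.

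Now suppose that $\|\Theta\|_F^2\geq C_0u_0^2\chi^2(r+\sqrt{rq})$ for a large constant $C_0$. Then $\lambda^2\geq C_0u_0^2\chi(r+\sqrt{rq})$. By \eqref{eq:conc} and $u_0\geq\tau$,
\[
\|Z^1(Z^2)^T-\Theta\Theta^T\|_{\op}\leq\tau^2(r+\sqrt{rq})+2\tau\sqrt r\,\lambda\leq\lambda^2/10 .
\]
It follows that $\|\Theta\Theta^T\hat v\|_2\geq0.8\lambda^2$. So $z=\Theta^T\hat v$ satisfies $\|z\|_2\geq0.8\lambda$. Write $\hat z=z+\xi$. The first bound in \eqref{eq:conc}, applied to each coordinate of $\xi$ and of $\Theta\xi$, gives $\|\xi\|_2\leq\tau\sqrt q$ and $\|\Theta\xi\|_2\leq\tau\|\Theta\|_F$.

For $i\in P'$ we have $\delta(i,c)\leq u_0$ by \eqref{eq:delta}. As $M_i-M_c$ has constant sign and $|\hat z|/\|\hat z\|_2$ has been tested, $|\langle M_i-M_c,\hat z\rangle|\leq u_0\|\hat z\|_2$. For every vector $y$,
\[
\|\Theta'y\|_2^2=\min_{a\in\mathbb R}\sum_{i\in P'}(\langle M_i,y\rangle-a)^2\leq\|\Theta y\|_2^2 .
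\]
In particular $\|\Theta'\hat z\|_2\leq u_0\sqrt r\,\|\hat z\|_2$ and $\|\Theta'\xi\|_2\leq\tau\sqrt\chi\,\lambda$. With $e=z/\|z\|_2$, we obtain
\[
\|\Theta'e\|_2\leq u_0\sqrt r+\frac{u_0\tau\sqrt{rq}+\tau\sqrt\chi\,\lambda}{0.8\lambda}\leq0.4\lambda,\qquad\text{while}\qquad\|\Theta e\|_2\geq\hat v^T\Theta e\geq0.8\lambda .
\]
Completing $e$ into an orthonormal basis gives
\[
\|\Theta'\|_F^2\leq\|\Theta\|_F^2-0.48\lambda^2\leq(1-0.48/\chi)\|\Theta\|_F^2 .
\]
The squared norm starts below $nd$ and never increases. By the choice of $t_{\max}$, it ends below $C_0u_0^2\chi^2(4p+\sqrt{4pq})$.
\end{proof}

\subsection{A covering of the rows}

Let $\delta_s$ be the pseudometric at the start of epoch $s$, and let $\delta_{s_{\max}}$ be the final one. The intervals
\[
B_s(c)=\{i:\delta_s(i,c)\leq u_s\},\qquad s=0,\dots,s_{\max},
\]
decrease with $s$ and contain $c$. Since $2^{s_{\max}}\geq n$, there is $s<s_{\max}$ with $|B_s(c)|\leq2|B_{s+1}(c)|$. We can thus assign to each $c$ a \emph{class} $(s,p)$, with $p$ a power of two, such that
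\begin{equation}\label{eq:class}
p\leq|B_{s+1}(c)|<2p,\qquad|B_s(c)|<4p .
\end{equation}
There are $O(\log^2n)$ classes. Fix one. Choose a minimal family of its members $c_1<\dots<c_G$ whose intervals $B_{s+1}(c_l)$ cover the class. By minimality, each row lies in at most two of these intervals. Hence $G\leq2n/p$.

Fix $h$ in the dyadic grid. Let $U_l,V_l,Q_l$ be the sets built for $(c_l,p,h)$ in epoch $s$, and let $P_l$ be the group of $c_l$ at the end of that epoch. By \eqref{eq:delta},
\begin{equation}\label{eq:sandwich}
\{i:\delta_{s+1}(i,c_l)\leq u_{s+1}+8\tau\}\subset P_l\subset\{i:\delta_s(i,c_l)\leq u_s-8\tau\}.
\end{equation}
The second inclusion already holds at the start of the epoch, so Lemma~\ref{lem:spectral} applies. Since $\delta_{s+1}(i,\hat\pi(i))\leq4\tau$, the first inclusion gives
\begin{equation}\label{eq:both}
i\in B_{s+1}(c_l)\ \Longrightarrow\ i\in P_l\text{ and }\hat\pi(i)\in P_l .
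\end{equation}

\begin{lemma}\label{lem:Q}
If $j\notin Q_l$, then $|M_{ij}-M_{i'j}|<h$ for all $i,i'\in P_l$. Moreover $\sum_l|Q_l|\leq C(1+k_h/p)\,d/h$.
\end{lemma}

\begin{proof}
Put $D_{lj}=\overline M_{U_l,j}-\overline M_{V_l,j}$. By \eqref{eq:conc}, its empirical version is within $2\tau/\sqrt{k_h}\leq h/4$ of it. So $D_{lj}<3h/4$ for $j\notin Q_l$, and $D_{lj}\geq h/4$ for $j\in Q_l$.

Let $i\in U_l$ be a real row. As $\hat\pi_s(i)\geq c_l+4p$, \eqref{eq:class} gives $\delta_s(\hat\pi_s(i),c_l)>u_s$. We also have $\delta_s(i,\hat\pi_s(i))\leq4\tau<u_s$. These two facts force $i>c_l$ and $\delta_s(i,c_l)>u_s-4\tau$. By \eqref{eq:sandwich}, $i$ lies above every row of $P_l$. In the same way, the rows of $V_l$ lie below $P_l$. This proves the first claim.

For the second, note that any $x$ consecutive ranks contain at most $2(x+4p)/p$ of the $c_l$, by \eqref{eq:class} and the overlap bound. With $a=\lceil16+2k_h/p\rceil$, we get $c_{l+a}\geq c_l+4p+k_h$ whenever $l+a\leq G$. Suppose that $l+2a\leq G$. Then $U_l$ has no virtual row, and each $i\in U_l$ satisfies $\hat\pi_s(i)<c_{l+a}$. If $i>c_{l+a}$, then $\delta_s(i,c_{l+a})\leq4\tau$, so $i<c_{l+a}+4p$ by \eqref{eq:class}. In all cases $i\leq c_{l+2a}$. Arguing symmetrically for $V_l$, we find
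\[
D_{lj}\leq M_{c_{l+2a},j}-M_{c_{l-2a},j},
\]
with the conventions $M_{c_l,j}=1$ for $l>G$ and $M_{c_l,j}=0$ for $l<1$. The right-hand sides are nonnegative, and their sum over $l$ is at most $4a$. So each $j$ belongs to at most $16a/h$ of the sets $Q_l$.
\end{proof}

\subsection{Conclusion}

Let $\cN$ be the number of pairs $(i,j)$ with $i$ in the class and $|M_{ij}-M_{\hat\pi(i),j}|>h$. By \eqref{eq:both} and Lemma~\ref{lem:Q}, each such pair lies in some $B_{s+1}(c_l)\times Q_l$.

If $p<k_h$, then \eqref{eq:l1}, the Cauchy--Schwarz inequality and $k_h\lesssim h^{-2}$ give
\[
\cN\leq\sum_l\frac{8p\tau\sqrt{|Q_l|}}{h}\lesssim\frac ph\sqrt{\frac np\cdot\frac{k_hd}{ph}}\lesssim\frac{\sqrt{nd/h}}{h^2}.
\]
If $p\geq k_h$, then $\sum_l|Q_l|\leq Cd/h$. We compare $M_i$ and $M_{\hat\pi(i)}$ with the mean row of $P_l$. Using \eqref{eq:both}, the injectivity of $\hat\pi$ and Lemma~\ref{lem:spectral}, we get
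\[
h^2\cN\leq4\sum_l\|\Theta(P_l,Q_l)\|_F^2\lesssim Gp+\sqrt{Gp\sum_l|Q_l|}\lesssim n+\sqrt{nd/h}.
\]
Summing over the classes proves the theorem for $h$ in the grid. Other values $h\geq1/(nd)$ follow by rounding down, and the bound is trivial for smaller $h$. \qed

\section{Proofs of Theorem~\ref{th:UB}, Proposition~\ref{prop:minimax} and the corollaries}

\begin{proof}[Proof of Theorem~\ref{th:UB}]
Index all matrices by the estimated ranks. Let $M^\circ$ be $M$ sorted by the true orders, and let $\Delta=M-M^\circ$. Put $\phi(h)=nh^{-5/2}\wedge n^{3/2}h^{-1}$. The matrix $\Delta$ is the sum of a row ranking error and a column ranking error. By Theorem~\ref{th:perm}, $\cN_h(\Delta)\lesssim\phi(h)$ and $\|\Delta\|_1\lesssim n^{3/2}$. Hence
\[
\sum_{i,j}(|\Delta_{ij}|-h)_+=\int_h^1\cN_t(\Delta)\,dt\lesssim h\,\phi(h).
\]
We also assume that \eqref{eq:conc} holds for all block averages of the last copy. The excluded events have probability $O(n^{-4})$, which is negligible in the expectations.

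Fix $l$, and write $h=h_l$ and $b=b_l$. The noise in each block average is at most $\tau/b\leq h$. Call an entry \emph{bad at level $l$} in any of the following cases.
\begin{itemize}
\item $M^\circ$ oscillates by more than $h$ on its block. Along each diagonal of blocks the oscillations add up to at most $1$. So this concerns at most $8nb/h\lesssim n/h^2\leq\phi(h)$ entries.
\item The mean of $(|\Delta|-h)_+$ on its block exceeds $h$. This concerns $\lesssim\phi(h)$ entries.
\item $|\Delta_{ij}|>h$. This also concerns $\lesssim\phi(h)$ entries.
\end{itemize}
At every other entry, $|\hat M^l_{ij}-M_{ij}|\leq5h_l$.

If an entry is bad at none of the levels $1,\dots,l$, then $\tilde M^l_{ij}=\hat M^l_{ij}$ by induction. The later levels move it by at most $15h_l$ in total, so $|\hat M_{ij}-M_{ij}|\leq20h_l$. Thus $\cN_{20h_l}(\hat M-M)\lesssim\phi(h_l)$. As $\phi(h)\geq n^2$ for $h\leq n^{-1/2}$, we obtain $\cN_h(\hat M-M)\lesssim\phi(h)$ for all $h$. Finally $\cL_h\leq\sum_{k\geq0}(2^{k+1}h)^2\cN_{2^kh}$, and $t^2\phi(t)\leq nt^{-1/2}\wedge n^{7/6}$ for all $t$.
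\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:minimax}]
Mao, Pananjady and Wainwright \cite{MPW} show that, in model \eqref{eq:model}, least squares over $\Cbiso$ has squared Frobenius risk $\lesssim n$. Its entries lie in $[0,1]$, so both losses are at most the squared Frobenius loss.

For the lower bound, form the pairs of players $\{2l-1,2l\}$, leaving the last player alone if $n$ is odd. Let every player beat those of earlier pairs with probability $1$. Draw the entries $M_{2l,2l-1}$ independently and uniformly in $\{1/2,1\}$. The resulting matrix is SST. With probability $e^{-2}$ the two players of a given pair never meet. In that case, any estimator of $M_{2l,2l-1}$ errs by at least $1/4$ with probability at least $1/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:K}]
The matrices in the previous proof belong to $\mathbb C_K$, which gives the minimax rate. Next, round the estimator of Theorem~\ref{th:UB} to the grid. An error of at most $1/(4K)$ becomes at most $n^{-1/2}$, and any other error is at most tripled. The risk is thus at most $n+9\,\E\cL_{1/(4K)}(\hat M-M)\lesssim n\sqrt K$. For the lower bound, apply Theorem~\ref{th:LB} with $h=1/(5K)$. By \eqref{eq:X}, \eqref{eq:small} and \eqref{eq:prior} below, its prior is supported on $\mathbb C_K$.
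\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:q}]
For $q\geq5/2$, Theorem~\ref{th:UB} gives
\[
\E\|\hat M-M\|_q^q\leq\E\|\hat M-M\|_{5/2}^{5/2}\lesssim\int_0^1h^{3/2}\,(n^2\wedge nh^{-5/2})\,dh\lesssim n .
\]
For $2\leq q<5/2$, apply Theorem~\ref{th:LB} with $\eta=(5/2-q)/2$ and $h=n^{-c(\eta)}$. Since $\|\Delta\|_q^q\geq h^{q-2}\cL_h(\Delta)$, the risk is at least $c(\eta)\,nh^{-\eta}$.
\end{proof}

\section{Proof of the low-degree lower bound}

We prove Theorem~\ref{th:LB}. Set
\[
J=\lceil8/\eta\rceil,\quad m=\Big\lfloor\frac1{100h}\Big\rfloor,\quad p=\frac nm,\quad\rho=m^{-1/2},\quad\theta=m^{-\eta},
\]
and define $\epsilon>0$ by
\begin{equation}\label{eq:eps}
\epsilon^2p\,(5h)^2=\theta .
\end{equation}
By taking $c=c(\eta)$ small, we may assume that $m$ is large and that $n$ exceeds any prescribed power of $m$. Note that $n\epsilon^2\leq1600m^3\leq m^4$ and $(5h)^2\leq\theta$.

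For $z\in\{0,1\}^{m\times m}$ and a set $S$ of color pairs, write $z^S=\prod_{(a,b)\in S}z_{ab}$. For a multilinear polynomial $\Phi(z)$, let $\cn\Phi$ be the sum of the absolute values of its coefficients. This norm is submultiplicative.

\subsection*{Step 1: Construction of the prior}

Take $\Omega$, $\mu^0$ and $G$ from Proposition~\ref{prop:trees}. Add the type $\omega_\star$, called a \emph{star}, and extend $G$ by setting $g_{ab}=0$ when an argument is $\omega_\star$. The kernel is still nondecreasing, and $0\leq G\leq2\omega_\star+1$. For $\gamma\in(0,1]$, to be fixed below, put $\sigma=\gamma/(2\omega_\star+1)$ and
\begin{equation}\label{eq:X}
X^z_{ab}(\omega,\omega')=5h\,z_{ab}\,\1\{\omega=\omega'=\omega_\star\}+\frac{\sigma}{\sqrt p}\,G_{ab}(\omega,\omega').
\end{equation}
We call the two terms the \emph{signal} and the \emph{background}. The background lies in $[0,\gamma/\sqrt p]$. Let $\delta_\star$ be the point mass at $\omega_\star$.

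\begin{lemma}\label{lem:match}
There is $C_1\geq0$, depending only on $J$, for which the following holds. Put $\bar\nu=m^{C_1}\gamma^{-J}\epsilon$ and assume that $\bar\nu\leq\min_{\omega\in\Omega}\mu^0(\omega)$. There are signed measures $\nu_{c,S}$ on $\Omega$, for $|S|\leq J$, with $\sum_{c,S}\|\nu_{c,S}\|_1\leq\bar\nu$, such that
\[
\mu^z_c=\mu^0+\epsilon\,\delta_\star+\nu^z_c,\qquad\nu^z_c=\sum_Sz^S\nu_{c,S},
\]
is a probability measure for all $c$ and $z$, and such that, for all $H\in\cT_J$,
\begin{equation}\label{eq:match}
\cn{t_H(\sqrt p\,X^z,\mu^z)-t_H(\sigma G,\mu^0)}\leq C_J\bar\nu^2 .
\end{equation}
\end{lemma}

\begin{proof}
Expand $t_H(\sqrt p\,X^z,\mu^z)$ by choosing one of the three parts of $\mu^z_c$ at each vertex. In $\sqrt p\,X^z$, the background is at most $1$ and the signal is at most $1/\epsilon$, by \eqref{eq:eps}. A set of $v\geq1$ vertices of a tree spans at most $v-1$ edges. So, in any term with a star, the stars and the signal together contribute a factor of at most $\epsilon$.

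Let $\Delta_H(z)$ be the sum of the terms with at least one star and no $\nu$. It does not depend on $\nu$, has degree at most $J$, and satisfies $\cn{\Delta_H}\leq C_J\epsilon$. The terms with one $\nu$ and no star add up to $\sigma^{|H|}\Lambda_H(\nu^z)$. Applying Proposition~\ref{prop:trees} to each monomial, we choose $\nu^z$ such that
\[
\sigma^{|H|}\Lambda_H(\nu^z)=-\Delta_H(z)\qquad\text{for all }H\in\cT_J .
\]
Since $|\cT_J|\leq m^{C_J}$ and $\sigma\geq\gamma m^{-C_J}$, we have $\sum_{c,S}\|\nu_{c,S}\|_1\leq m^{C_1}\gamma^{-J}\epsilon$, with $C_1$ independent of $\gamma$.

For a single vertex $H$, the equation says that $\nu_c^z(\Omega)=-\epsilon$. So $\mu_c^z$ has mass one, and it is nonnegative by the assumption on $\bar\nu$. The term using $\mu^0$ everywhere is $t_H(\sigma G,\mu^0)$. Every remaining term has at least two factors $\nu$, or one factor $\nu$ and a star. As $\epsilon\leq\bar\nu\leq1$, this proves \eqref{eq:match}.
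\end{proof}

We now fix
\[
\gamma=m^{-C_1-4J^2}.
\]
Since $\epsilon^2\leq m^4/n$, we can make $\bar\nu$ smaller than any prescribed power of $1/m$ by taking $c$ small. In particular Lemma~\ref{lem:match} applies. We will also use
\begin{equation}\label{eq:small}
\gamma/\sqrt p\leq n^{-1/2}\leq h/10,\qquad m\gamma^2\leq\theta,\qquad n\bar\nu^2\leq m^{2C_1+4}\gamma^{-2J}.
\end{equation}

Split the players into an upper half (the rows) and a lower half (the columns). Split each half into $m$ fixed groups of size at most $p$, which defines a color $c(v)\in[m]$ for each player $v$. Draw the $z_{ab}$ as independent Bernoulli$(\rho)$ variables. Given $z$, draw independent types $\omega_v\sim\mu^z_{c(v)}$. For a row $i$ of color $a$ and a column $j$ of color $b$, put $X_{ij}=X^z_{ab}(\omega_i,\omega_j)$ and
\begin{equation}\label{eq:prior}
M_{ij}=\tfrac12+10h(a+b-2)+X_{ij},\qquad M_{ji}=1-M_{ij}.
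\end{equation}
Within each half, put $M_{ij}=1/2$. All entries lie in $[1/4,3/4]$.

The kernel $X^z$ is nondecreasing and takes values in $[0,10h]$. So the entries $M_{ij}\geq1/2$ in \eqref{eq:prior} are nondecreasing in $i$ and in $j$, for the lexicographic order on (color, type). Rank the lower half first, by decreasing (color, type), and then the upper half, by increasing (color, type). All columns of $M$ are nondecreasing for this ranking, so $M\in\Csst$.

\subsection*{Step 2: Reduction to cumulants}

An \emph{edge} is a pair $e=(i,j)$ made of a row and a column. Its color pair is $c(e)=(c(i),c(j))$. Fix an edge $e_0=(i_0,j_0)$ and let
\[
x=z_{c(e_0)}\1\{\omega_{i_0}=\omega_{j_0}=\omega_\star\},\qquad\bar x=\E x=\rho\epsilon^2,\qquad\Sigma_k=\sum_{e_1,\dots,e_k}\kappa(x,X_{e_1},\dots,X_{e_k})^2 .
\]
The sum is over all lists of $k$ edges, with repetitions allowed, and $\Sigma_0=\bar x^2$. The next lemma is the bound of \cite{SW}, adapted to our design.

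\begin{lemma}\label{lem:SW}
Every real-valued estimator $f$ of degree $D$ satisfies $\E[fx]^2\leq\E[f^2]\sum_{k=0}^D32^k\Sigma_k$.
\end{lemma}

\begin{proof}
Condition on the design. Let $\xi_t=2y_t-1$ and $\vartheta_t=2M_{x_t}-1\in[-1/2,1/2]$. Write $f=\sum_\alpha f_\alpha\xi^\alpha$, over sets $\alpha$ of at most $D$ observations. We can generate $\xi_t$ as follows. With probability $1/2$ it equals an independent uniform sign $\zeta_t$, and otherwise it is a sign with mean $2\vartheta_t$. Then $\E[\xi_t\mid M,\zeta]=\zeta_t/2+\vartheta_t$. With $f'_\beta=\sum_{\alpha\supset\beta}f_\alpha\E[\vartheta^{\alpha\setminus\beta}]$, we get $\E[f\mid\zeta]=\sum_\beta2^{-|\beta|}f'_\beta\zeta^\beta$. Hence $\E[f^2]\geq\sum_\beta4^{-|\beta|}(f'_\beta)^2$.

Let $\kappa_\beta$ be the joint cumulant of $x$ and $(\vartheta_t)_{t\in\beta}$. The moment--cumulant formula gives $\E[x\vartheta^\alpha]=\sum_{\beta\subset\alpha}\kappa_\beta\E[\vartheta^{\alpha\setminus\beta}]$. So $\E[fx]=\sum_\beta\kappa_\beta f'_\beta$, and
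\[
\E[fx]^2\leq\E[f^2]\sum_{|\beta|\leq D}4^{|\beta|}\kappa_\beta^2 .
\]
Each $\vartheta_t$ is either constant, or equal to $\pm2X_e$ plus a constant for some edge $e$. The edges are observed independent $\mathrm{Poi}(2)$ numbers of times. So the expected number of lists of $k$ distinct observations falling on a given list of edges is $2^k$. We conclude by the Cauchy--Schwarz inequality over the design.
\end{proof}

\begin{proposition}\label{prop:cum}
For all $k\geq1$, we have $\Sigma_k\leq\bar x^2\,(C_Jk^C\sqrt\theta)^k$.
\end{proposition}

Steps 3 and 4 prove this proposition.

\subsection*{Step 3: Expansion of the cumulants}

Fix $e_1,\dots,e_k$, and put $W_0=x$ and $W_l=X_{e_l}$ for $l\geq1$. We view a \emph{block} $B\subset\{0,\dots,k\}$ as the multigraph with edges $(e_l)_{l\in B}$. A block containing $0$ is called a \emph{root block}. Let $\kappa_B(z)$ be the joint cumulant of $(W_l)_{l\in B}$ given $z$. It vanishes unless $B$ is connected, because the types are independent given $z$.

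For a non-root block, let $\kappa^0_B$ be the same cumulant when all types are drawn from $\mu^0$. It does not depend on $z$, and we put $\tilde\kappa_B=\kappa_B-\kappa_B^0$. For a root block, put $\tilde\kappa_B=\kappa_B$. Cumulants of order at least two are invariant under shifts. So the law of total cumulance \cite{Br} gives
\begin{equation}\label{eq:total}
\kappa(W_0,\dots,W_k)=\sum_{\mathcal P}\kappa\big(\tilde\kappa_B(z):B\in\mathcal P\big),
\end{equation}
where $\mathcal P$ ranges over the partitions of $\{0,\dots,k\}$ into connected blocks.

We claim that each $\tilde\kappa_B$ is a sum of at most $(C|B|)^{C|B|}$ terms of the form
\begin{equation}\label{eq:term}
w\,z^{c(F)}\,\Phi(z),\qquad\cn\Phi\leq1,\quad\deg\Phi\leq3J^2\ell .
\end{equation}
Here $F\subset B$ is a set of \emph{signal edges}, $c(F)$ is the set of their color pairs, and $0\leq\ell\leq2|B|$ is an integer. Each term also has a set $V_\star$ of \emph{starred} vertices, which contains both ends of every signal edge. We call $(V_\star,F,\ell)$ the \emph{decoration} of the term. There are two cases.

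\emph{Short trees.} These are the non-root blocks with $|B|\leq J$ edges and $|B|+1$ vertices. By the moment--cumulant formula, $p^{|B|/2}\kappa_B(z)$ is a fixed polynomial in the densities $t_H(\sqrt p\,X^z,\mu^z)$ of the subtrees $H$ of $B$. Its degree in $z$ is at most $|B|(1+2J)\leq3J^2$. By \eqref{eq:match} and $0\leq t_H(\sigma G,\mu^0)\leq1$, we can write $\tilde\kappa_B$ as a single term, with
\begin{equation}\label{eq:wtree}
V_\star=F=\emptyset,\qquad\ell=1,\qquad w=C_J\,\bar\nu^2p^{-|B|/2}.
\end{equation}

\emph{Other blocks.} Write $\kappa_B(z)$ as a signed sum of products of conditional moments, repeating terms to absorb the integer coefficients. In each moment, choose one of $\mu^0$, $\epsilon\delta_\star$ and $\nu_c^z$ at each vertex, and choose the signal or the background at each edge. The variable $x$ counts as a signal edge. Let $V_\star$ be the set of vertices that receive $\epsilon\delta_\star$ in at least one moment, and let $\ell$ be the total number of factors $\nu_c^z$. A nonzero term then has the form \eqref{eq:term}, with
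\begin{equation}\label{eq:w}
w=\epsilon^{|V_\star|}\,\bar\nu^{\,\ell}\,(5h)^{|F\setminus\{0\}|}\,(\gamma/\sqrt p)^{|B\setminus F|}.
\end{equation}
For a non-root block, the terms that use only $\mu^0$ add up to $\kappa_B^0$ and are removed. So every term has $V_\star\neq\emptyset$ or $\ell\geq1$. This proves the claim.

\medskip
For sets $Z_1,\dots,Z_r$ of color pairs, the moment--cumulant formula gives
\[
|\kappa(z^{Z_1},\dots,z^{Z_r})|\leq r^{2r}\rho^{|Z_1\cup\dots\cup Z_r|}.
\]
By independence, this cumulant vanishes unless the intersection graph of $Z_1,\dots,Z_r$ is connected. Insert \eqref{eq:term} into \eqref{eq:total}. By multilinearity and $\cn\Phi\leq1$, each resulting cumulant is bounded in absolute value by its maximum over all replacements of the polynomials $\Phi$ by monomials $z^{S_B}$, with $|S_B|\leq3J^2\ell_B$. The square of this maximum is at most the sum of the squares. With the Cauchy--Schwarz inequality, we obtain
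\begin{equation}\label{eq:master}
\kappa(W_0,\dots,W_k)^2\leq(Ck)^{Ck}\sum_{\mathcal P}\ \sum_{\text{decorations}}\ \sum_{(S_B)}\ \rho^{2|\bigcup_BZ_B|}\prod_{B\in\mathcal P}w_B^2 .
\end{equation}
Here $Z_B=c(F_B)\cup S_B$, and the last sum is restricted to the choices for which the intersection graph of $(Z_B)_{B\in\mathcal P}$ is connected.

\subsection*{Step 4: Summation over the edges}

We sum \eqref{eq:master} over $e_1,\dots,e_k$. Fix the partition, the shape of each block (that is, which ends of its edges coincide) and the decorations.

Call a non-root block \emph{critical} if it has at most $J$ edges, is not a tree, and has $\ell=0$. List the root block first and the critical blocks last. By connectivity, the critical blocks can be ordered so that each has a signal edge whose color pair lies in $Z_{B'}$ for an earlier block $B'$. Mark one end of that edge. We also fix this order and these marks. Altogether there are at most $(Ck)^{Ck}$ possibilities for what we have fixed.

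We first choose the sets $S_B$. For block $B$ there are at most $(m^2+1)^{3J^2\ell_B}\leq m^{7J^2\ell_B}$ choices, and we charge this factor to $B$. We then choose the vertices, block after block. A color is \emph{old} if it appears in some $S_B$ or at a vertex already chosen, and \emph{new} otherwise. At any time there are at most $C_Jk$ old colors.

In a block with a starred vertex, we choose the vertices along a spanning tree. The tree grows from the edge $e_0$ in the root block, from the marked vertex in a critical block, and from any starred vertex otherwise. When a signal edge of the tree leads to a new color, its color pair differs from $c(e_0)$ and from all pairs obtained earlier in this way. We may therefore assign one factor $\rho^2$ of \eqref{eq:master} to that edge, and one more to $e_0$. By \eqref{eq:w}, each edge other than $e_0$ contributes as follows, including the sum over the vertex to which it leads.
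\begin{itemize}
\item A signal edge of the tree leads to a starred vertex. By \eqref{eq:eps} and $m\rho^2=1$, it contributes at most $\epsilon^2(5h)^2\,p\,(C_Jk+m\rho^2)\leq C_Jk\theta$.
\item A background edge of the tree contributes at most $n\gamma^2/p=m\gamma^2\leq\theta$.
\item An edge outside the tree contributes at most $(5h)^2\leq\theta$.
\end{itemize}

Let $e=|B\setminus\{0\}|$ and $\beta=\bar\nu^2m^{7J^2}$. Recall that $\beta$ is smaller than any prescribed power of $1/m$. We now show that the root block contributes at most $\bar x^2(C_Jk\sqrt\theta)^e$, and every other block at most $(C_Jk\sqrt\theta)^e$.

\begin{enumerate}
\item \emph{The root block.} The edge $e_0$ and its two ends contribute $\rho^2\epsilon^4=\bar x^2$. The total is at most $\bar x^2\beta^\ell(C_Jk\theta)^e$.

\item \emph{A critical block.} The marked vertex is starred and has an old color, so it contributes at most $C_Jk\,p\epsilon^2$. At least one edge lies outside the spanning tree. Together with the marked vertex, it contributes at most $C_Jk\,p\epsilon^2(5h)^2=C_Jk\theta$. The total is at most $(C_Jk\theta)^e$.

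\item \emph{Any other block with a starred vertex.} The first vertex contributes $n\epsilon^2\leq m^4$, so the total is at most $m^4\beta^\ell(C_Jk\theta)^e$. If $\ell\geq1$, then $m^4\beta^\ell\leq1$. If $\ell=0$, then $e>J$, because the block is neither critical nor a short tree. In that case $m^4\leq\theta^{-J/2}\leq\theta^{-e/2}$.

\item \emph{A short tree.} By \eqref{eq:wtree} and \eqref{eq:small}, the contribution is at most
\[
C_J\,m^{7J^2}n^{e+1}\bar\nu^4p^{-e}=C_J\,m^e(n\bar\nu^2)\beta\leq C_J\,m^{J+2C_1+4}\gamma^{-2J}\beta\leq\theta^e .
\]

\item \emph{Any other block without a starred vertex.} Here $\ell\geq1$ and all edges are background. If the block has $v$ vertices, it contributes at most $n^v\beta^\ell(\gamma^2/p)^e$. If $v\leq e$, this is at most $(m\gamma^2)^e\leq\theta^e$. Otherwise the block is a tree with $e\geq J+1$. By \eqref{eq:small}, it then contributes at most
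\[
n\beta\,(m\gamma^2)^e\leq\big[m^{2C_1+7J^2+J+5}\gamma^2\big](m\gamma^2)^{e-J-1}\leq\theta^e .
\]
Indeed, by the choice of $\gamma$, the bracket equals $m^{-J^2+J+5}\leq\theta^{J+1}$.
\end{enumerate}

The numbers $e$ add up to $k$. Multiplying these bounds proves Proposition~\ref{prop:cum}. \qed

\subsection*{Step 5: Conclusion}

If $c$ is small and $D\leq h^{-c}$, then $32C_JD^C\sqrt\theta\leq1/2$. Lemma~\ref{lem:SW} and Proposition~\ref{prop:cum} then give $\E[fx]^2\leq2\bar x^2\E[f^2]$. In other words,
\begin{equation}\label{eq:final}
\big|\E[f\mid x=1]\big|\leq\sqrt2\,\E[f^2]^{1/2}\qquad\text{for every $f$ of degree }D.
\end{equation}

Let $\hat M$ have degree $D$, and let $\Delta=\hat M_{e_0}-M_{e_0}$. With $(a,b)=c(e_0)$, put $f=\hat M_{e_0}-\frac12-10h(a+b-2)$. By \eqref{eq:small} and \eqref{eq:prior}, we have $f=\Delta+5hx+r$ with $0\leq r\leq h/10$. Suppose that
\[
\E\big[\Delta^2\1\{|\Delta|>h\}\big]\leq\bar xh^2 .
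\]
Since $|\Delta|\leq h+\Delta^2\1\{|\Delta|>h\}/h$, we get $\E[|\Delta|\mid x=1]\leq2h$. Hence $\E[f\mid x=1]\geq3h$. On the other hand, as $\bar x$ is small,
\[
\E[f^2]^{1/2}\leq h\sqrt{1+\bar x}+5h\sqrt{\bar x}+h/10\leq2h .
\]
This contradicts \eqref{eq:final}, because $2\sqrt2<3$. So every edge contributes more than $\bar xh^2$ to the risk. There are at least $n^2/5$ edges, and \eqref{eq:eps} gives
\[
\E\,\cL_h(\hat M-M)\geq\frac{n^2}{5}\,\rho\,\epsilon^2h^2=\frac{n\,m^{1/2-\eta}}{125}.
\]
Since $m\geq1/(200h)$, Theorem~\ref{th:LB} follows. \qed

\section{Proof of Proposition~\ref{prop:trees}}

\subsection*{Step 1: The kernel}

Choose a root $o(T)$ in each $T\in\cT_J$. For each subset $F$ of the edges of $T$, let $T_F$ be a new copy of the colored vertex set of $T$, with edge set $F$. Let $\Gamma$ be the disjoint union of all the $T_F$. We call its vertices \emph{roles}. Add isolated roles so that every color has the same number $R$ of roles, with $J+1\leq R\leq m^{C_J}$. Number the roles of each color from $0$ to $R-1$.

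Let $\mu^0$ be the law of $\omega=U_0+\dots+U_{J+1}$, where the $U_l$ are independent and uniform on $\{0,\dots,R-1\}$. Its support is $\Omega=\{0,\dots,(J+2)(R-1)\}$, and each point has mass at least $R^{-J-2}$. The role of a type $\omega$ is $\omega\bmod R$. Let $g_{ab}(\omega,\omega')=1$ if the corresponding roles, of colors $a$ and $b$, are adjacent in $\Gamma$, and $0$ otherwise.

Under $\mu^0$, the role is uniform and independent of any $J+1$ of the $U_l$. Expanding $\omega^e$ into monomials therefore gives
\begin{equation}\label{eq:spline}
\E[\omega^e\mid\omega\bmod R]=\E[\omega^e]\qquad\text{for }0\leq e\leq J .
\end{equation}

\subsection*{Step 2: Removing the additive part at the root}

Let $t_{H,v}(\omega)$ be the density of $H$ under $\mu^0$ when the type of the vertex $v$ is fixed to $\omega$. Then
\[
\Lambda_H(\nu)=\sum_{v}\int t_{H,v}\,d\nu_{c(v)} .
\]
When the roles are fixed, the integrand that defines $t_{H,v}$ has degree at most $J$ in each type. By \eqref{eq:spline}, $t_{H,v}(\omega)=\Psi_{H,v}(\omega\bmod R,\omega)$, where
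\[
\Psi_{H,v}(r,y)=\E\prod_{uu'\in H}\big(y_u+y_{u'}+\1\{r_u\text{ and }r_{u'}\text{ are adjacent in }\Gamma\}\big).
\]
In this formula $(r_v,y_v)=(r,y)$. For $u\neq v$, $r_u$ is a uniform role of color $c(u)$ and $y_u\sim\mu^0$, and all these variables are independent.

The function $\Psi_{H,v}(r,\cdot)$ is a polynomial of degree at most $J$. The points $r,r+R,\dots,r+JR$ belong to $\Omega$, because $R\geq J+1$. Lagrange extrapolation from these points to $0$ gives a signed measure $\lambda_r$, with $\|\lambda_r\|_1\leq C_J$, such that
\[
\int t_{H,v}\,d\lambda_r=\Psi_{H,v}(r,0)
\]
whenever $v$ has the color of $r$.

Expand the product in $\Psi_{H,v}(r,0)$ according to the set of edges that take the indicator. Let $H'$ be the connected component of $v$ in this set. Only the factor coming from $H'$ depends on $r$. Hence
\begin{equation}\label{eq:hom}
\Psi_{H,v}(r,0)=\sum_{H'}\alpha(H,H',v)\,R^{-|H'|}\,\mathrm{hom}(H',v;\Gamma,r).
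\end{equation}
The sum is over the subtrees $H'$ of $H$ that contain $v$. The last factor counts the color-preserving homomorphisms from $H'$ to $\Gamma$ that send $v$ to $r$. The coefficients $\alpha$ do not depend on $r$, and $\alpha(H,H,v)=1$.

\subsection*{Step 3: A triangular system}

Let $r(T,F)$ be the copy of $o(T)$ in $T_F$. Define
\[
\nu^T=\sum_F(-1)^{|T|-|F|}\lambda_{r(T,F)}
\]
on the color of $o(T)$, and $\nu^T=0$ on the other colors. Then $\|\nu^T\|_1\leq C_J$. By inclusion--exclusion,
\[
\sum_F(-1)^{|T|-|F|}\,\mathrm{hom}(H',v;\Gamma,r(T,F))
\]
is the number of color-preserving homomorphisms from $H'$ to $T$ that send $v$ to $o(T)$ and use every edge of $T$. There is none if $|H'|<|T|$. If $|H'|=|T|$, such a homomorphism is a bijection on edges and on vertices, hence an isomorphism. Using \eqref{eq:hom} and summing over $v$, we obtain
\[
\Lambda_H(\nu^T)=R^{-|T|}\,|\mathrm{Aut}(T)|\,\1\{H=T\}\qquad\text{whenever }|H|\leq|T| .
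\]

Thus the square matrix $A=(\Lambda_H(\nu^T))_{H,T\in\cT_J}$ can be written as $A_0+A_1$. Here $A_0$ is diagonal with entries at least $R^{-J}$, and $(A_1)_{H,T}=0$ unless $|H|>|T|$. It follows that $(A_0^{-1}A_1)^{J+1}=0$, so
\[
A^{-1}=\sum_{l=0}^J(-A_0^{-1}A_1)^lA_0^{-1}.
\]
The dimension of $A$ and the absolute values of its entries are at most $m^{C_J}$. The same is therefore true of $A^{-1}$. The map $b\mapsto\sum_T(A^{-1}b)_T\,\nu^T$ is the required right inverse. \qed

\end{document}
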